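\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\mR{\mathbb R}
\def\mS{\mathbb S}
\def\mE{\mathbb E}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[The Alexandrov--Fenchel inequality in high dimensions]{The Sharp Alexandrov--Fenchel Area Inequality For All $k$-Convex Hypersurfaces In High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that for every $k\ge2$ and all sufficiently large $n$, the round sphere is the unique minimizer of the total $k$th mean curvature among closed $k$-convex hypersurfaces of given area in $\mR^{n+1}$. The hypersurfaces may be immersed and may have any topology. They are not assumed to be star-shaped or $(k+1)$-convex. The proof minimizes a logarithmic Sobolev functional over weights on a fixed hypersurface, and uses the Poincar\'e inequality satisfied by the minimizing weight. As applications, in these dimensions we remove star-shapedness from a family of inequalities of Ding and Li, and we obtain the sharp lower bound for the total scalar curvature of hypersurfaces with positive scalar curvature.
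\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed hypersurface in $\mR^{n+1}$ with area $A(M)$ and principal curvatures $\kappa$. Let $p_k=\sigma_k(\kappa)/\binom nk$ be its normalized $k$th mean curvature, and let $\omega_n=A(\mS^n)$. For convex $M$, the Alexandrov--Fenchel inequalities give
\begin{equation}\label{AF}
\int_Mp_k\,dA\ \ge\ \omega_n^{\frac kn}A(M)^{\frac{n-k}{n}}.
\end{equation}
We call $M$ \emph{$k$-convex} if, for some unit normal field, $\kappa$ lies everywhere in the closure of $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. A long-standing problem asks whether \eqref{AF} and the other quermassintegral inequalities hold for all $k$-convex hypersurfaces. Trudinger \cite{T} proposed a proof in 1994, but it is incomplete; see \cite{GL}.

Guan and Li \cite{GL} settled the star-shaped case by means of the expanding flows of Gerhardt \cite{G} and Urbas \cite{U}. Ding and Li \cite{DL} found further monotone quantities along such flows and, still for star-shaped hypersurfaces, derived inequalities for $\int_Mp_k^\iota$ and for weighted curvature integrals. Recent extensions concern spiral-star-shaped \cite{L} and axisymmetric \cite{SW} hypersurfaces. With optimal transport, Chang and Wang \cite{CW1} removed star-shapedness at the cost of assuming $(k+1)$-convexity and of losing the sharp constant. Under the same stronger convexity, sharp bounds by the enclosed volume are proved in \cite{CW2,Q}. For $k=1$, inequality \eqref{AF} holds for outward minimizing domains (see \cite{AFM}), and the case $n=2$ was recently solved by Li and Li \cite{LL2} and by Fogagnolo and Mazzieri \cite{FM}. In \cite{LL1}, the sharp inequality between $\int p_{n-1}$ and $\int p_{n-2}$ is proved for $(n-1)$-convex topological spheres. To our knowledge, there is no pair $2\le k\le n-1$ for which the literature contains \eqref{AF} under $k$-convexity alone.

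We prove the following
\begin{theorem}\label{t1}
For every integer $k\ge2$ there is $n_0(k)$ with the following property. If $n\ge n_0(k)$, then \eqref{AF} holds for every smooth, closed, $k$-convex hypersurface immersed in $\mR^{n+1}$. Equality holds if and only if $M$ is a round sphere.
\end{theorem}

The case $k=2$ gives an intrinsic statement.

\begin{corollary}\label{c1}
Let $n\ge n_0(2)$. If a closed Riemannian $n$-manifold with scalar curvature $R>0$ admits an isometric immersion in $\mR^{n+1}$, then
$$\int_MR\,dA\ge n(n-1)\,\omega_n^{\frac2n}A(M)^{\frac{n-2}n},$$
with equality only for round spheres.
\end{corollary}

Remark: Theorem \ref{t1} does not settle the whole problem. The number $n_0(k)$ is not explicit. The case $k=1$ is not covered, since we use the bound $|h|\le H$ on the second fundamental form. Nor do we compare $\int p_k$ with $\int p_l$ for $1\le l<k$.

Let us describe the proof. The Minkowski formula with a unit vector field $X$ bounds $\int p_{j+1}$ from below by an integral of the $j$th Newton tensor against $dX$. If $X$ is an optimal transport map, this loses a factor $1+o(1)$ as $n\to\infty$, because the Newton tensors can be far from isotropic. For a smooth field close to $x/|x|$, the anisotropy can be removed by an integration by parts. However, such a field can only be adapted to a hypersurface that is concentrated near one sphere.

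We create this situation by minimizing a logarithmic Sobolev functional over probability densities on $M$. As in the work of Rothaus \cite{R}, the minimizer satisfies a Poincar\'e inequality. This inequality is used twice. It first forces the minimizer to concentrate near a single sphere. It then improves the constant in the logarithmic Sobolev inequality for the radial projection, by the mechanism of Fathi, Indrei and Ledoux \cite{FIL}. The improvement absorbs all the error terms, so that the final inequality is exact. Our use of optimal transport follows Brendle and Eichmair \cite{BE}; see also \cite{B,C,CW1}.

The paper is arranged in the following way. Section 2 collects algebraic and analytic tools. In Section 3 we introduce the minimizing weight and prove that it concentrates near a unit sphere. Section 4 estimates the weighted curvature integrals, and Section 5 estimates the entropy of the radial projection. Theorem \ref{t1} is proved in Section 6, and the applications are given in Section 7.

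\section{Preliminary}

Throughout, $k\ge2$ is fixed and $n$ is large. The letters $c,C$ denote positive constants depending only on $k$. Norms of tensors are Hilbert--Schmidt norms.

\subsection{Elementary symmetric functions}
Write $(\lambda|i)$ for the vector $\lambda$ with its $i$th entry deleted. We use the following standard facts; see \cite{HS,LT}. If $\lambda\in\Gamma_{j+1}$, then $(\lambda|i)\in\Gamma_j$ and $\lambda$ has at least $j+1$ positive entries. The quotient $\sigma_j/\sigma_{j-1}$ is concave on $\Gamma_j$. The second assertion below is an inequality of Lin and Trudinger \cite{LT}. We prove it because we need a constant independent of $n$.

\begin{lemma}\label{l21}
Let $\lambda\in\Gamma_{j+1}$ with $\lambda_1\ge\dots\ge\lambda_n$, and put $t_i=\sigma_j(\lambda|i)/\sigma_j(\lambda)$. Then $\sum_i(t_i-1)^2\le j^2$. Moreover $t_i\ge c_j>0$ for $i\ge j+1$, where $c_j$ depends only on $j$.
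\end{lemma}

\begin{proof}
The case $j=0$ is trivial. For $j\ge1$ and any real vector $\lambda$, Newton's inequality gives
\begin{align*}
\sigma_{j-1}\sigma_{j-1}(\lambda|i)-\sigma_j\sigma_{j-2}(\lambda|i)&=\sigma_{j-1}(\lambda|i)^2-\sigma_j(\lambda|i)\sigma_{j-2}(\lambda|i)\\
&\ge\tfrac1j\sigma_{j-1}(\lambda|i)^2 .
\end{align*}
Multiply by $\lambda_i^2$ and sum, using $\sum_i\lambda_i^2\sigma_{l-1}(\lambda|i)=\sigma_1\sigma_l-(l+1)\sigma_{l+1}$. We get
\begin{equation}\label{alg}
\sum_i\lambda_i^2\sigma_{j-1}(\lambda|i)^2\le j^2\sigma_j^2-j(j+1)\sigma_{j+1}\sigma_{j-1}.
\end{equation}
Since $1-t_i=\lambda_i\sigma_{j-1}(\lambda|i)/\sigma_j$, the first assertion follows.

The $t_i$ are nondecreasing in $i$, so it remains to bound $t_{j+1}$. Let $\lambda'=(\lambda|j+1)\in\Gamma_j$, $\sigma_l'=\sigma_l(\lambda')$ and $a=\lambda_{j+1}\sigma'_{j-1}/\sigma'_j>0$. Then $t_{j+1}=1/(1+a)$ and $\sigma'_{j+1}\ge-\lambda_{j+1}\sigma'_j$. Apply \eqref{alg} to $\lambda'$ and keep only the term $i=j$. By induction $\sigma_{j-1}(\lambda'|j)\ge c_{j-1}\sigma'_{j-1}$. Hence $c_{j-1}^2a^2\le j^2+j(j+1)a$, and $a$ is bounded.
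\end{proof}

\subsection{Hypersurfaces in $\mR^{n+1}$}
Let $x:M\to\mR^{n+1}$ be closed, connected and $k$-convex, with unit normal $\nu$, second fundamental form $h=d\nu$, mean curvature $H=np_1$ and connection $\nabla$. \emph{Integrals without an indicated measure are taken over $M$ with respect to $dA/\omega_n$.} Put
$$Q=p_0+p_1+\dots+p_{k-1}\ \ge\ 1+p_1 .$$
Let $T_j$ be the Newton tensors and $\tau_j=T_j/\big((n-j)\binom nj\big)$. These tensors are divergence free, commute with $h$, and satisfy
\begin{equation}\label{tau}
\tr\tau_j=p_j,\qquad \tau_j:h=p_{j+1},\qquad \tau_j=\frac{p_j\,\mathrm{Id}-j\,h\tau_{j-1}}{n-j}.
\end{equation}
By Lemma \ref{l21}, continuity, and $\sigma_2\ge0$, we have
\begin{equation}\label{taub}
0\le\tau_j\le\frac Cn\,p_j\,\mathrm{Id}\quad(0\le j\le k-1),\qquad |h|\le H.
\end{equation}
For $X:M\to\mR^{n+1}$ write $\tau:dX=\sum\tau_{ab}\<\nabla_aX,e_b\>$, where $\{e_a\}$ is an orthonormal tangent frame. For Lipschitz $F$ and $X$, the divergence theorem gives the Minkowski formula
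\begin{equation}\label{M}
\int Fp_{j+1}\<X,\nu\>=\int F\,\tau_j:dX+\int\tau_j(\nabla F,X^\top).
\end{equation}

\begin{lemma}\label{l22}
Let $0<\eps\le1/n$, $0\le j\le k-1$ and $\tilde\tau_j=\sum_{i=0}^j\binom ji\eps^{j-i}\tau_i$. Then for every symmetric $S\ge0$,
$$\tilde\tau_j:S\ge p_j\big(\eps^C\det S/Q\big)^{1/n}.$$
\end{lemma}

\begin{proof}
The tensor $\tilde\tau_j$ is the normalized Newton tensor of $\lambda=\kappa+(\eps,\dots,\eps)\in\Gamma_k$. Its eigenvalues are $t_i\,p_j(\lambda)/(n-j)$, and $p_j(\lambda)\ge p_j$. By the arithmetic-geometric mean inequality it suffices to show $\prod t_i\ge\eps^C/Q$. We may assume $j\ge1$.

We have $\sum(t_i-1)=-j$, and $\log t\ge(t-1)-(t-1)^2$ for $t\ge\frac12$. So the product of all $t_i\ge\frac12$ is at least $e^{-j-j^2}$. At most $4j^2$ factors remain, and those with $i>j$ are at least $c_j$. For $i\le j$, concavity gives $\sigma_j(\lambda|i)/\sigma_{j-1}(\lambda|i)\ge\eps$, so that $1/t_i\le1+\lambda_i/\eps$. Finally, for $l\le j$ we have $\sigma_l(\lambda)\ge\lambda_1\sigma_{l-1}(\lambda|1)$, and by induction $\lambda_1\cdots\lambda_l\le\sigma_l(\lambda)\le Cn^kQ$. Thus $\prod_{i\le j}\max(1,\lambda_i)\le Cn^kQ$, which proves the claim.
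\end{proof}

\subsection{Optimal transport}
The next lemma is the Jacobian estimate of \cite{BE}, for the uniform measure on the ball.

\begin{lemma}\label{l23}
Let $w>0$ be smooth with $\int w=1$. There is a semiconvex function $u$ on $M$ with $|\nabla u|\le1$ such that at almost every point, for some $y$ with $y^2\le1-|\nabla u|^2$,
$$S:=\nabla^2u+yh\ge0,\qquad \det S\ge\frac{w}{2n+2}.$$
\end{lemma}

\begin{proof}
Let $u$ be a convex $1$-Lipschitz potential on $\mR^{n+1}$ for the optimal coupling of $x_\#(w\,dA/\omega_n)$ with the uniform probability measure on the unit ball $B$. Then $\int_Ew\le|\partial u(x(E))|/|B|$ for compact $E\subset M$. The restriction of $u$ to $M$ is semiconvex, so its subdifferential is differentiable almost everywhere.

At such a point, write $M$ as a graph over its tangent plane, with coordinate $v$. Let $J$ be the compact set of $y$ with $\nabla u+y\nu\in\partial u(x(0))$. For $y\in J$ the function $u-\<\nabla u(0)+y\nu(0),x\>$ has a minimum at $v=0$, so $\nabla^2u+yh\ge0$. If $(\xi,y)\in\partial u(x(v))$, then $\xi=\nabla u+(\nabla^2u+yh)v+o(|v|)$ and $\mathrm{dist}(y,J)\to0$ as $v\to0$. Taking $E=\{|v|\le\rho\}$, using Fubini's theorem in $y$, and letting $\rho\to0$, we obtain
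$$w|B|/\omega_n\le\int_J\det(\nabla^2u+yh)\,dy.$$
Since $J\subset[-1,1]$ and $\omega_n=(n+1)|B|$, the lemma follows.
\end{proof}

Approximate $u$ by smooth functions whose Hessians are uniformly bounded below and converge almost everywhere. For Lipschitz $F\ge0$ and $\alpha\ge0$, Fatou's lemma gives
\begin{align}
\int F\,\tilde\tau_j:\nabla^2u&\le-\int\tilde\tau_j(\nabla F,\nabla u),\label{ibp1}\\
\int F\big[(1+\alpha|\nabla u|^2)\Delta u+2\alpha\nabla^2u(\nabla u,\nabla u)\big]&\le-\int(1+\alpha|\nabla u|^2)\<\nabla F,\nabla u\>.\label{ibp2}
\end{align}
Take $F=w$ and $\alpha=0$, and use $\Delta u+H\ge n(\det S)^{1/n}$ and Jensen's inequality. This gives a form of the Michael--Simon inequality:
\begin{equation}\label{MS}
\frac1n\int w\log w\le\log\int\Big(wp_1+\frac{|\nabla w|}n\Big)+\frac{\log(2n+2)}n .
\end{equation}

\subsection{The heat semigroup on $\mS^n$}
Let $\gamma$ be the uniform probability measure on $\mS^n$, $D$ the connection and $P_t=e^{t\Delta}$ the heat semigroup. For $U>0$ put
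$$\Ent(U)=\int U\log\frac{U}{\int U\,d\gamma}\,d\gamma,\qquad\cI(U)=\int\frac{|DU|^2}{U}\,d\gamma.$$
The following facts can be found in \cite{BGL}:
\begin{gather}
|DP_tw|\le P_t|Dw|,\qquad 2t|DP_tw|^2\le P_t(w^2)-(P_tw)^2\le2tP_t|Dw|^2,\label{h1}\\
t|D\log P_tU|^2\le\log\frac{\sup U}{\inf U},\qquad \Ent(U)\le\frac{\cI(U)}{2n}.\label{h2}
\end{gather}
For $U_t=P_tU$ we also have $\frac d{dt}\Ent(U_t)=-\cI(U_t)$ and
\begin{equation}\label{h3}
\frac d{dt}\cI(U_t)=-2\int|D^2\log U_t|^2U_t\,d\gamma-2(n-1)\cI(U_t).
\end{equation}
By the Gaussian isoperimetric inequality on $\mS^n$ \cite{BGL}, a set of measure $a\le\frac12$ has perimeter at least $ca\sqrt{n\log(1/a)}$. Hence for Lipschitz $w\ge0$,
\begin{equation}\label{iso}
\int w\,d\gamma\le\frac Cn\int|Dw|\,d\gamma\qquad\text{if }\gamma(w>0)\le4e^{-n}.
\end{equation}

Finally, let $L_\alpha$ be the rotation fields of an orthonormal basis of $\mathfrak{so}(n+1)$. They commute with $P_t$ and satisfy $\sum(L_\alpha w)^2=|Dw|^2$. At a given point the basis can be chosen so that $n$ of these fields are orthonormal and have zero covariant derivative there. Therefore $|D^{i+1}w|^2\le\sum|D^iL_\alpha w|^2$, and \eqref{h1} gives
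\begin{equation}\label{h4}
|D^2P_tw|^2\le\frac{P_t|Dw|^2}{2t},\qquad|D^3P_{2t}w|^2\le\frac{P_{2t}|Dw|^2}{4t^2}.
\end{equation}

\section{A Priori Estimates}

In Sections 3--6 we consider a sequence of dimensions $n\to\infty$ and closed connected $k$-convex hypersurfaces $M=M_n$ with
\begin{equation}\label{hyp}
\int1=1,\qquad\int p_k\le1.
\end{equation}
We shall prove that $M_n$ is a unit sphere for large $n$. The symbol $o(1)$ refers to this sequence.

For $F\ge0$ let $\cD(F)=4n^{-2}\int Q|\nabla\sqrt F|^2$. We minimize
$$\cE(f)=\int f(p_k-1)+K\cD(f)-\frac1{2n}\int f\log f\qquad\text{among }f\ge0\text{ with }\int f=1.$$
Here $K=1+\max(C_1,C_2)$, where $C_1$ and $C_2$ are the constants in \eqref{C1} and \eqref{C2}. They depend only on $k$. Constants which also depend on $K$ are written $c_K,C_K$.

The problem is subcritical, so it has a smooth positive minimizer $f$; see \cite{R}. By \eqref{hyp}, $E_0:=\cE(f)\le\cE(1)\le0$. We set
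$$d\mu=f\,dA/\omega_n,\qquad g=\tfrac1n\nabla\log f,\qquad\text{so that}\quad\cD(f)=\int Q|g|^2d\mu.$$

\begin{lemma}\label{l31}
For every Lipschitz function $\eta$ on $M$,
\begin{gather}
\int f\eta^2\Big(p_k-1-\frac{\log f}{2n}\Big)+K\cD(f\eta^2)\le\frac{4K}{n^2}\int Q|\nabla\eta|^2d\mu,\label{EL}\\
\Var_\mu(\eta)\le\frac{4K}n\int Q|\nabla\eta|^2d\mu.\label{P}
\end{gather}
\end{lemma}

\begin{proof}
The Euler--Lagrange equation is
$$-\frac{4K}{n^2}\mathrm{div}(Q\nabla\sqrt f)+\Big(p_k-1-\frac{\log f}{2n}\Big)\sqrt f=E_0\sqrt f.$$
Multiplying by $\eta^2\sqrt f$ shows that the left side of \eqref{EL} equals the right side plus $E_0\int f\eta^2$. This proves \eqref{EL}. By the same identity, if $\int\eta^2d\mu=1$ then the inequality $\cE(f\eta^2)\ge E_0$ reads $\int\eta^2\log\eta^2d\mu\le\frac{8K}n\int Q|\nabla\eta|^2d\mu$. Linearizing at $\eta=1$ gives \eqref{P}.
\end{proof}

\begin{lemma}\label{l32}
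The following hold.

(i) $\int Q\,d\mu\le C$, $\ \cD(f)=o(1)$ and $\int(\log f)_+d\mu=o(n)$.

(ii) If $\sqrt F$ is Lipschitz, then $\int FQ\le C\int Fp_k+C\cD(F)$.

(iii) $\int\eta\,p_j\,d\mu=\int\eta\,d\mu+o(1)$ for $j\le k$, uniformly over all $\eta$ with $|\eta|\le1$ and $|\nabla\eta|\le n^{3/4}$.
\end{lemma}

\begin{proof}
Let $V=\int(1+f)Q\ge2$. Apply Lemma \ref{l23} with $w=(1+f)Q/V$ and Lemma \ref{l22} with $\eps=1/(nV)$. Note that $0\le\tilde\tau_j:h\le p_{j+1}+C\eps Q$ and $|y|\le1-\frac12|\nabla u|^2$. With $\Lambda=(nV)^{-C/n}$, inequality \eqref{ibp1} gives, for $0\le j\le k-1$,
\begin{equation}\label{ch1}
\begin{split}
\int F\big(p_{j+1}-\Lambda(1+f)^{\frac1n}p_j\big)\ge{}&\frac12\int Fp_{j+1}|\nabla u|^2\\
&-C\eps\int FQ-\frac Cn\int Q|\nabla u||\nabla F|.
\end{split}
\end{equation}
Now take $\alpha=\frac16$ in \eqref{ibp2}. Since $|h|\le H$ and $|y|(1+\frac12|\nabla u|^2)\le1$, the bracket there is at least $(1+\frac16|\nabla u|^2)\tr S-H$. Hence
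\begin{equation}\label{ch2}
\int F\big(p_1-\Lambda(1+f)^{\frac1n}\big)\ge\frac\Lambda6\int F|\nabla u|^2-\frac Cn\int|\nabla u||\nabla F|.
\end{equation}

We first bound $V$. From $E_0\le0$ and \eqref{MS},
$$\int fp_k+\cD(f)\le C+\log\big(V+\sqrt{\cD(f)}\big),$$
so the left side is at most $C\log V$. Iterating \eqref{ch1} with $F=1+f$ gives $\Lambda^kV\le C\sqrt{V\log V}$. Thus $V\le C$ and $\Lambda=1-o(1)$.

For general $F$, iterating \eqref{ch1} now gives
$$\int FQ\le C\int Fp_k+o(1)\int FQ+C\Big(\cD(F)\int FQ\Big)^{1/2},$$
which proves (ii).

Next take $F=f$. Add \eqref{ch1} for $1\le j\le k-1$ to the average of \eqref{ch2} and of \eqref{ch1} for $j=0$. The positive terms on the right are at least $c\int Q|\nabla u|^2d\mu$. By Young's inequality,
\begin{equation}\label{C1}
\int f(p_k-1)\ge\frac\Lambda n\int(\log f)_+d\mu-C_1\cD(f)-o(1).
\end{equation}
Since $E_0\le0$ and $K\ge C_1+1$, we obtain (i), and then $\int p_k\,d\mu\le1+o(1)$.

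For (iii) we may assume $0\le\eta\le1$. Put $a_j=\int\eta p_j\,d\mu$ and $b_j=\int(1-\eta)p_j\,d\mu$. By \eqref{ch1} and (i), $a_{j+1}\ge a_j-o(1)$ and $b_{j+1}\ge b_j-o(1)$. Since $a_k+b_k\le a_0+b_0+o(1)$, all these inequalities are equalities up to $o(1)$.
\end{proof}

We now show that $\mu$ concentrates near one unit sphere.

\begin{proposition}\label{p33}
After a translation, the functions $r=|x|$ and $z=x/|x|$ satisfy
$$\int z\,d\mu=0,\qquad\int|r-1|\,d\mu=o(1).$$
\end{proposition}

\begin{proof}
For the moment let $\int x\,d\mu=0$. Then $\int|x|^2d\mu\le C_K$ by \eqref{P}. Choose a point of $M$ at random according to $\mu$, and let $Z$ be an independent standard Gaussian vector in $\mR^d$, $d=n+1$. Let $\rho_s$ be the density of $\xi_s=\sqrt n\,x+\sqrt sZ$, and put
$$v_s=\nabla\log\rho_s,\qquad \mathsf h(s)=-\mE\log\rho_s(\xi_s),\qquad J(s)=\mE|v_s(\xi_s)|^2 .$$

\emph{Step 1. For fixed $s>0$, $\ \mathsf h(s)\le\frac d2\log(2\pi e)+n\log(1+\sqrt s)+o(n)$.}

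Let $w$ be the conditional density on $M$ of the random point given $\xi_s$. It is $f$ times a Gaussian factor, divided by $\rho_s(\xi_s)$. Since $\int f\log f\ge0$ by \eqref{hyp},
$$\mE\int w\log w=\int f\log f+\mathsf h(s)-\frac d2\log(2\pi es)\ge\mathsf h(s)-\frac d2\log(2\pi es).$$
At the random point, $|\nabla\log w|/n\le|g|+|Z|/\sqrt{sn}$. By \eqref{MS}, Jensen's inequality and Lemma \ref{l32}, the left side is at most $n\log(1+s^{-1/2})+o(n)$.

\emph{Step 2. For fixed $s>0$, $\ J(s)\le n+o(n)$.}

In $\nabla\rho_s$, split the gradient of the Gaussian kernel into its parts tangent and normal to $M$. Integrating the tangential part by parts gives
$$v_s(\xi_s)=-\mE\big[\sqrt n\,(p_1\nu-g)+s^{-1/2}\<Z,\nu\>\nu\ \big|\ \xi_s\big].$$
If $|\phi|\le1$, then $x\mapsto\mE\phi(\sqrt nx+\sqrt sZ)$ is $\sqrt{n/s}$-Lipschitz. So Lemma \ref{l32}(iii) shows that $\mE[p_1|\xi_s]\to1$ in $L^1$. Hence $(|v_s(\xi_s)|/\sqrt n-1)_+\to0$ in $L^1$. This quantity is bounded in $L^4$, because $v_s(\xi_s)=-s^{-1/2}\mE[Z|\xi_s]$. So it tends to zero in $L^2$.

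\emph{Step 3. Near equality in Stam's inequality.}

Put $N=d/J$. The classical identities $\mathsf h'=J/2$ and $J'=-\mE|\nabla v_s|^2$, together with $\mE\,\mathrm{div}\,v_s=-J$, give
\begin{equation}\label{N}
N'=1+\frac d{J^2}\,\mE\big|\nabla v_s+N^{-1}\mathrm{Id}\big|^2\ge1 .
\end{equation}
Apply Steps 1 and 2 at a small time $s_0$, integrate from $s_0$, and let $n\to\infty$ and then $s_0\to0$. We get $N(1)\ge2-o(1)$ and $\mathsf h(2)\le\frac d2\log(6\pi e)+o(n)$. Stam's inequality $2\pi eN\le e^{2\mathsf h/d}$ (the Euclidean logarithmic Sobolev inequality, see \cite{BGL}) gives $N(2)\le3+o(1)$. By \eqref{N} there is $s=s_n\in[1,2]$ such that $N=N(s)=1+s+o(1)$ and the map $\Psi(\xi)=\xi+Nv_s(\xi)$ satisfies
$$\mE|\nabla\Psi(\xi_s)|^2=o(n),\qquad\mE|\Psi(\xi_s)|^2\le C_Kn.$$

\emph{Step 4. The center.}

Fix $L\ge1$, and let $\Psi_L$ be $\Psi$ followed by the nearest point projection onto the ball of radius $L\sqrt n$. For $x\in\mR^d$ put $b(x)=\mE\Psi_L(\sqrt nx+\sqrt sZ)$ and $\eta=|db|^2/n^2$. Gaussian integration by parts gives $|db|\le Ln$ and $|d^2b|\le2Ln^{3/2}$. Thus $\eta\le L^2$ and $|\nabla\eta|\le4L^2\sqrt n$, while $\int\eta\,d\mu=o(1)$ by Step 3. By \eqref{P} and Lemma \ref{l32}(iii),
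$$\Var_\mu(b)\le4Kn\int Q\eta\,d\mu=o(n).$$
The Gaussian Poincar\'e inequality gives $\mE|\Psi_L(\xi_s)-b(x)|^2=o(n)$. So $\Psi_L(\xi_s)$ has variance $o(n)$. It differs from $\Psi(\xi_s)$ with probability at most $C_K/L^2$, and $L$ is arbitrary. Hence there are points $a=a_n$, of bounded norm, such that $\Psi(\xi_s)/\sqrt n-a\to0$ in probability.

Let $R=\int|x-a|\,d\mu$. By \eqref{P}, $\Var_\mu|x-a|\le C_K/n$. Therefore, up to terms tending to zero in probability,
$$R^2+s=|\xi_s/\sqrt n-a|^2=N^2|v_s(\xi_s)|^2/n.$$
The right side is nonnegative and has mean $1+s+o(1)$. So $R\le1+o(1)$.

Now move the origin to a minimum point of $a\mapsto\int|x-a|\,d\mu$. Then $\int z\,d\mu=0$, $\int r\,d\mu\le1+o(1)$ and $\Var_\mu(r)=o(1)$. Suppose that $\int r\,d\mu\le1-2\eps$ along a subsequence, for a fixed $\eps>0$. Then \eqref{M} with $j=0$, $F=f$ and $X=x/\max(r,1-\eps)$ gives $\int p_1\,d\mu\ge(1-\eps)^{-1}-o(1)$. This contradicts Lemma \ref{l32}(iii).
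\end{proof}

\section{Weighted Curvature Integrals Near The Sphere}

The errors in Section 3 are absolute. From now on every error is measured against
$$\Theta=\int Q\,(\theta^2+|g|^2)\,d\mu,\qquad\theta=|\nu-z|.$$
Our aim is to show that $\Theta=0$.

Let $\zeta=|r-1|+(\log f)_+/n$. Then $|\nabla\zeta|\le\theta+|g|$ and $\int\zeta\,d\mu=o(1)$. Choose $\delta=\delta_n\to0$ with $\delta\ge n^{-1/10}$ and $\mu(\zeta\le\delta)\ge\frac12$. Let $\chi$ be the piecewise linear function of $\zeta$ which equals $1$ for $\zeta\le3\delta$ and $0$ for $\zeta\ge4\delta$. We fix
$$F=f\chi^2 .$$
On the support of $F$ we have $|r-1|\le4\delta$ and $\log(fr^n)\le8\delta n$. Also $\int Q|\nabla\chi|^2d\mu\le2\Theta/\delta^2$, and hence $\cD(F)\le C\Theta$.

\begin{lemma}\label{l41}
We have
$$\int_{\{\zeta\ge3\delta\}}\big(Q+Q|g|^2+\zeta\big)\,d\mu\le\frac{C_K\Theta}{n\delta^2}=o(1)\Theta.$$
\end{lemma}

\begin{proof}
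The function $(\zeta-\delta)_+$ vanishes on a set of measure at least $\frac12$. So \eqref{P} gives $\int(\zeta-\delta)_+^2d\mu\le C_K\Theta/n$. Let $\eta=\min(1,(\zeta-2\delta)_+/\delta)$. Then $\int\eta^2(1+\zeta)\,d\mu\le C_K\Theta/(n\delta^2)$. By \eqref{EL}, the same bound holds for $\int f\eta^2p_k+\cD(f\eta^2)$. By Lemma \ref{l32}(ii), it holds for $\int\eta^2Q\,d\mu$ as well.
\end{proof}

We regard functions on $\mS^n$ as functions on $M$ by composing with $z$.

\begin{proposition}\label{p42}
Let $\psi=\psi_n$ be smooth and $m=m_n\ge0$ continuous on $\mS^n$. Suppose that $\sup m=o(1)$ and that, for a constant $L\ge1$ independent of $n$,
\begin{equation}\label{adm}
|D\psi|\le m,\qquad|D^2\psi|\le L\sqrt n\,m,\qquad|D^3\psi|\le Ln\,m.
\end{equation}
Put $\cN=\int FQm^2$ and $k_n=\sum_{j=0}^{k-1}\frac n{n-j}=k+o(1)$. Then there is $\Theta'\ge0$ with $\Theta\le C(\Theta'+\cN)$ such that
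\begin{equation}\label{main}
\int F\Big(\frac{k_n}n\Delta\psi-\frac k2|D\psi|^2-\frac kn\log(fr^n)\Big)+c\,\Theta'\le o(1)(\Theta+\cN).
\end{equation}
Here $\Delta$ is the Laplacian of $\mS^n$, and $c,C$ do not depend on $L$.
\end{proposition}

\begin{proof}
All pointwise estimates are on the support of $F$. Let $Y=D\psi$, and let $B$ be $D^2\psi$, extended to a symmetric matrix on $\mR^{n+1}$ by $Bz=0$. Define
$$X=a\,(z+rY),\qquad a=(1+r^2|Y|^2)^{-1/2},\qquad q_j=\frac1r-\frac{|Y|^2}2+\frac{\Delta\psi}{n-j}.$$
Then $|X|=1$ and $|X-z|\le Cm$. Since $|\Delta\psi|\le Lnm$, we have $q_j=1+o(1)$. Moreover $|\nabla q_j|\le C\theta+CL\sqrt n\,m$. Put $F_k=F$ and $F_j=q_jF_{j+1}$. Then
\begin{equation}\label{Fj}
F_j=(1+o(1))F,\qquad\tfrac1n|\nabla F_j|\le\tfrac Cn|\nabla F|+o(1)F(\theta+m).
\end{equation}

\emph{Step 1. The expansion of $\tau_j:dX$.}
The ambient derivative of $z+rY$ is
$$r^{-1}(\mathrm{Id}-z\otimes z)+B+Y\otimes z-z\otimes Y .$$
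The antisymmetric part does not contribute, so
$$\tau_j:dX=a\Big(\frac{p_j-\tau_j(z^\top,z^\top)}r+\tau_j:B\Big)+\tau_j(X^\top,\nabla\log a).$$
We have $|z^\top|\le\theta$, $|\nabla\log a|\le CL\sqrt n\,m^2$ and $|\tau_j:B|\le CLp_jm$. The trace of $B$ on $TM$ is $\Delta\psi-B(\nu,\nu)$, and $|B(\nu,\nu)|\le|B|\theta^2$. Hence \eqref{tau} and \eqref{taub} give, for $0\le j\le k-1$,
\begin{equation}\label{exp}
\tau_j:dX=q_jp_j-\frac j{n-j}(h\tau_{j-1}):B+o(1)\,p_j(\theta^2+m^2).
\end{equation}

\emph{Step 2. The anisotropic term.} We claim that for $1\le j\le k-1$,
\begin{equation}\label{aniso}
\Big|\int F_{j+1}\,(h\tau_{j-1}):B\Big|\le CL\sqrt n\,(\Theta+\cN).
\end{equation}
Write $\tau=\tau_{j-1}$. Differentiating $Bz=0$ gives $(\nabla_aB)z=-Be_a/r$. Therefore
$$(h\tau):B=\tau:d(B\nu)+r^{-1}\tau:B-\sum\tau_{ab}\big\<(\nabla_aB)(\nu-z),e_b\big\>.$$
Since $|\tau|\le CQ/\sqrt n$ and $|\nabla B|\le C(|D^3\psi|+|D^2\psi|)$, the last term is at most $CL\sqrt n\,Qm\theta$ in absolute value. For the first term use \eqref{M} with the field $B\nu$, together with $|B\nu|\le L\sqrt n\,\theta$ and $|\<B\nu,\nu\>|\le L\sqrt n\,\theta^2$. The second term equals $\tau:dY+r^{-1}\tau(z^\top,Y^\top)$. For it use \eqref{M} with the field $Y$, together with $|\<Y,\nu\>|\le m\theta$. In both cases the curvature appearing in \eqref{M} is $p_j\le Q$. So \eqref{aniso} follows from \eqref{taub}, \eqref{Fj} and the Cauchy--Schwarz inequality.

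\emph{Step 3. Summation.} Let $\vartheta=|X-\nu|$, so that $\<X,\nu\>=1-\vartheta^2/2$ and $|X^\top|\le\vartheta$. By \eqref{M}, \eqref{Fj}, \eqref{exp} and \eqref{aniso},
\begin{equation}\label{step}
\begin{split}
\int F_{j+1}p_{j+1}\ge{}&\int F_jp_j+\frac13\int Fp_{j+1}\vartheta^2\\
&-\frac Cn\int Q\vartheta|\nabla F|-o(1)(\Theta+\cN).
\end{split}
\end{equation}
We also need to control $\int F\vartheta^2$. Apply \eqref{M} with $j=0$ and the weight $F\vartheta^2$. By \eqref{exp}, $\tau_0:dX=1+o(1)$. Since $\<dX,X\>=0$ and $|h|\le H$,
$$\tfrac12|\<\nabla\vartheta^2,X^\top\>|=\big|h(X^\top,X^\top)+\<dX(X^\top),\nu-X\>\big|\le(H+CL\sqrt n)\vartheta^2 .$$
It follows that
\begin{equation}\label{PL}
\int F\vartheta^2\le C\int Fp_1\vartheta^2+\frac Cn\int\vartheta|\nabla F|.
\end{equation}
Sum \eqref{step} over $0\le j\le k-1$, and use \eqref{PL} and Young's inequality. We obtain
\begin{equation}\label{C2}
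\int Fp_k\ge\int F\prod_{j=0}^{k-1}q_j+c\int FQ\vartheta^2-C_2\cD(F)-o(1)(\Theta+\cN),
\end{equation}
where $c$ and $C_2$ depend only on $k$.

We have $q_0^k\ge1+k(q_0-1)+\frac12(q_0-1)^2$ and $|q_j-q_0|\le CLm/n$. Hence
$$\prod q_j-1\ge\sum(q_j-1)-o(1)m^2\ge\frac{k_n}n\Delta\psi-\frac k2|Y|^2-k\log r-o(1)m^2.$$
Set $\Theta'=\int FQ\vartheta^2+\cD(F)$. Combine \eqref{C2} with \eqref{EL} for $\eta=\chi$, and recall that $K\ge C_2+1$. This gives \eqref{main} with $\frac1{2n}\log f$ in place of $\frac kn\log f$. By $\int f\log f\ge0$ and Lemma \ref{l41}, we have $\frac1n\int F\log f\ge-o(1)\Theta$, so \eqref{main} follows. Finally, $\Theta\le C(\Theta'+\cN)$ by Lemma \ref{l41} and $\theta\le\vartheta+Cm$.
\end{proof}

Taking $\psi=m=0$ in Proposition \ref{p42}, we find
\begin{equation}\label{small}
\Theta\le C\delta.
\end{equation}

\section{Entropy Estimates}

Fix $s\in(0,1)$, to be chosen at the very end, and put $t=s/n$. Constants $C_s$ and the terms $o(1)$ may depend on $s$ and $K$. The constants $C$, $C_K$ and $c_K$ do not depend on $s$. Let $\varrho=z_\#\mu$ and $\varrho_t=P_t\varrho$. By Proposition \ref{p33}, these probability measures on $\mS^n$ have barycenter zero. We write $\|\cdot\|$ for the total variation of a measure.

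We first transfer the Poincar\'e inequality \eqref{P} to the sphere and remove the weight $Q$.

\begin{lemma}\label{l51}
(i) For every bounded measurable $w\ge0$ on $\mS^n$,
$$\int FQ\,P_tw\le C\int w\,d\varrho_t+C_s\,\Theta\sup w.$$
(ii) For every Lipschitz vector-valued function $w$ on $\mS^n$,
$$\Var_{\varrho_t}(w)\le\frac{C_K}n\int|dw|^2d\varrho_t+\frac{C_s\Theta}n\big(\sup|dw|^2+\delta^{-2}\sup|w|^2\big).$$
\end{lemma}

\begin{proof}
(i) We may assume $\sup w=1$. Put $\bar w=P_tw$. By \eqref{h1}, $|\nabla\bar w|^2\le Cn\bar w/s$ on the support of $F$. Hence $\theta|\nabla\bar w|/n\le\bar w+C_s\theta^2$. For $j\le k-2$, formula \eqref{M} with $X=z$ and the weight $F\bar w$ gives
\begin{align*}
\int F\bar wp_{j+1}&\le\int Fp_{j+1}\theta^2+2\int F\bar wp_j+\frac Cn\int p_j\theta\,\big(|\nabla F|+F|\nabla\bar w|\big)\\
&\le C\int F\bar wp_j+C_s\Theta.
\end{align*}
Since $\int F\bar w\le\int w\,d\varrho_t$, the claim follows by induction on $j$.

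(ii) By \eqref{h1},
\begin{align*}
\Var_{\varrho_t}(w)&\le2t\int|dw|^2d\varrho_t+\Var_\mu(P_tw)\\
&\le2t\int|dw|^2d\varrho_t+2\Var_\mu(\chi P_tw)+2\mu(\chi<1)\sup|w|^2.
\end{align*}
The last term is controlled by Lemma \ref{l41}. For the middle term use \eqref{P}, the bound $|\nabla(\chi P_tw)|^2\le C\chi^2P_t|dw|^2+2|\nabla\chi|^2\sup|w|^2$, and (i).
\end{proof}

Next we bound the last term of the integral in \eqref{main} by an entropy on the sphere.

\begin{lemma}\label{l52}
There is a Lipschitz function $U>0$ on $\mS^n$ with $|\log U|\le2\sqrt\delta\,n$ and $\|U\gamma-\varrho_t\|\le C\Theta$, such that
$$\int F\log(fr^n)\le\Ent(P_tU)+\big(C\sqrt s+o(1)\big)n\Theta.$$
\end{lemma}

\begin{proof}
Write $\cH(G)=\int(G\log G-G+1)\,d\gamma$. The integrand is nonnegative. If $\int G\,d\gamma\le2$, then $0\le\cH(G)-\Ent(G)\le|\int G\,d\gamma-1|$.

\emph{Step 1. Radial projection.}
Let $y=\<z,\nu\>$. Let $\beta=\beta(y)\in[0,1]$ be a fixed smooth cutoff, equal to $0$ for $y\le\frac12$ and to $1$ for $y\ge\frac34$. Define $G$ on $\mS^n$ by summing $F\beta r^n$ over the fibers of $z$. On the support of $F\beta$ the map $z$ is a local diffeomorphism with Jacobian $yr^{-n}$, and its inverse has derivative of operator norm at most $C$. So $G$ is Lipschitz and
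$$G\gamma=z_\#(\chi^2\beta y\,\mu)\le\varrho,\qquad\|\varrho-G\gamma\|\le C\Theta.$$
The last bound uses $1-\beta y\le C\theta^2$ and Lemma \ref{l41}.

Differentiating the sum gives $|DG|\le J_1+J_2$. Here $J_1$ collects the derivatives of $fr^n$, and $J_2$ those of $\chi^2\beta$. We have $|\nabla\log(fr^n)|\le Cn(|g|+\theta)$ and $|\nabla\beta|\le C(H+2)\theta^2$. By the Cauchy--Schwarz inequality and Lemma \ref{l41},
\begin{equation}\label{J}
\int\frac{J_1^2}G\,d\gamma\le Cn^2\Theta,\qquad\int J_2\,d\gamma\le Cn\Theta.
\end{equation}
Each term of the sum defining $G$ is at most $\min(G,e^{8\delta n})$. Split $F=F\beta y+F(1-\beta y)$, and use $\log(fr^n)\le8\delta n$ and $-\chi^2\beta\log(\chi^2\beta)\le1-\chi^2\beta$. We get
\begin{equation}\label{e1}
\int F\log(fr^n)\le\int G\min(\log G,8\delta n)\,d\gamma+o(n)\Theta.
\end{equation}

\emph{Step 2. Truncation and smoothing.}
Let $w=(\sqrt G-\frac12e^{n/2})_+$. Then $\gamma(w>0)\le4e^{-n}$. By \eqref{iso} and \eqref{J},
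$$\int w^2d\gamma\le\frac Cn\int\frac{w(J_1+J_2)}{\sqrt G}\,d\gamma\le C\Big(\Theta\int w^2d\gamma\Big)^{1/2}+C\Theta.$$
Hence $\int(G-e^n)_+d\gamma\le4\int w^2d\gamma\le C\Theta$.

Let $G_1$ be $G$ truncated to the interval $[e^{-n},e^n]$. By \eqref{h2}, $|D\log P_\tau G_1|^2\le2n/\tau$ for $\tau>0$. By \eqref{h1} and \eqref{J},
$$\cI(P_\tau G_1)\le\int|D\log P_\tau G_1|\,P_\tau|DG_1|\,d\gamma\le Cn\big(\Theta\,\cI(P_\tau G_1)\big)^{1/2}+Cn\Theta\sqrt{n/\tau}.$$
Thus
\begin{equation}\label{fish}
\cI(P_\tau G_1)\le Cn^2\Theta\,(n\tau)^{-1/2}\qquad(0<\tau\le1/n).
\end{equation}
Integrating up to $\tau=1/n$ and using \eqref{h2} there gives $\Ent(G_1)\le Cn\Theta$. Moreover $\gamma(G\le e^{-n})\le2\cH(G_1)$, so that $|\int G_1d\gamma-1|\le C\Theta+2e^{-n}\cH(G_1)$. Consequently
\begin{equation}\label{H1}
\begin{gathered}
\cH(G_1)\le Cn\Theta,\qquad\gamma(G\le e^{-n})\le Cn\Theta,\\
\int(G_1-G)_+d\gamma\le Cne^{-n}\Theta.
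\end{gathered}
\end{equation}
Put $G_2=P_tG_1$. Then $\|G_2\gamma-\varrho_t\|\le C\Theta$. The integral on the right of \eqref{e1} is at most $\cH(G_1)+o(n)\Theta$. By \eqref{fish},
\begin{equation}\label{e2}
\int F\log(fr^n)\le\cH(G_2)+\big(C\sqrt s+o(1)\big)n\Theta.
\end{equation}

\emph{Step 3. A second truncation.}
Now let $w=(\log G_2-\sqrt\delta\,n)_+$. Then $w\le n$ and $|Dw|\le C_sn$, and \eqref{fish} gives $\int|Dw|^2d\varrho_t\le C_sn^2\Theta$. Since $\cH(G_2)\le Cn\Theta$, we have $\varrho_t(w>0)\le C\Theta/\sqrt\delta$, which is $o(1)$ by \eqref{small}. Hence Lemma \ref{l51}(ii) gives $\int w^2d\varrho_t\le C_sn\Theta/\delta^2$. By \eqref{H1} and $G\gamma\le\varrho$, the same bound holds for $\int w^2G_2\,d\gamma$. Therefore
$$\int_{\{\log G_2>2\sqrt\delta n\}}G_2\log G_2\,d\gamma\le\frac2{\sqrt\delta\,n}\int w^2G_2\,d\gamma\le C_sn^{1/4}\Theta.$$
The set $\{\log G_2<-2\sqrt\delta\,n\}$ has measure at most $2\cH(G_2)\le Cn\Theta$.

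Let $U$ be $G_2$ truncated to $[e^{-2\sqrt\delta n},e^{2\sqrt\delta n}]$. The last two estimates show that $\int|U-G_2|\,d\gamma=o(1)\Theta$ and $\cH(G_2)\le\cH(U)+o(n)\Theta$. Finally, by \eqref{h3} and \eqref{fish},
$$\Ent(U)-\Ent(P_tU)\le t\,\cI(U)\le t\,\cI(G_2)\le C\sqrt s\,n\Theta.$$
Together with \eqref{e2}, this proves the lemma.
\end{proof}

The Poincar\'e inequality now improves the logarithmic Sobolev inequality in \eqref{h2}. The argument adapts that of \cite{FIL}.

\begin{lemma}\label{l53}
We have $\Ent(P_tU)\le\dfrac{1-c_K}{2n}\,\cI(P_tU)+o(n)\Theta$.
\end{lemma}

\begin{proof}
For $t\le\tau\le t+\frac1n$ let $U_\tau=P_\tau U$, and regard $v=D\log U_\tau$ as an $\mR^{n+1}$-valued function. By \eqref{h2}, $|v|^2\le4\sqrt\delta\,n^2/s=o(n^2)$. Put $w=P_\tau v$ and $w_0=\int w\,d\varrho_t$. By \eqref{h1}, we have $|w|^2=o(n^2)$, $|dw|^2=o(n^3)$ and $|dw|^2\le P_\tau|dv|^2$. Using \eqref{h1}, Lemma \ref{l51}(ii) and $\|U\gamma-\varrho_t\|\le C\Theta$, we obtain
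\begin{align*}
\int|v-w_0|^2U_\tau\,d\gamma&=\int(P_\tau|v|^2-|w|^2)U\,d\gamma+\int|w-w_0|^2U\,d\gamma\\
&\le\frac{C_K}n\int|dv|^2U_\tau\,d\gamma+o(n^2)\Theta.
\end{align*}
Since $\varrho_t$ has barycenter zero, $|\int vU_\tau\,d\gamma|=n|\int zU_\tau\,d\gamma|\le Cn\Theta$. By \eqref{small}, the square of this is $o(n^2)\Theta$. So the last estimate remains true with $w_0$ replaced by $0$. As $|dv|^2=|D^2\log U_\tau|^2+|v|^2$, formula \eqref{h3} gives
$$\frac d{d\tau}\cI(U_\tau)\le-2n(1+b)\,\cI(U_\tau)+o(n^3)\Theta,$$
where $b>0$ depends only on $k$ and $K$. We integrate this and use \eqref{h2} at the final time:
\begin{align*}
\Ent(U_t)&\le\int_t^{t+1/n}\cI(U_\tau)\,d\tau+\frac{\cI(U_{t+1/n})}{2n}\\
&\le\Big(\frac{1-e^{-2(1+b)}}{1+b}+e^{-2(1+b)}\Big)\frac{\cI(U_t)}{2n}+o(n)\Theta.
\end{align*}
The factor in parentheses is less than $1$.
\end{proof}

\section{Proof Of Theorem 1.1}

We continue with a sequence satisfying \eqref{hyp}. Let $U$ be given by Lemma \ref{l52}, and define
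$$\varphi=\log P_tU,\qquad I=\frac{\cI(P_tU)}{n^2},\qquad\psi=-\frac1nP_{2t}\varphi,\qquad m^2=\frac1{n^2}P_{2t}|D\varphi|^2.$$
By \eqref{h2}, $\sup|D\varphi|=o(n)$, so $\sup m=o(1)$. By \eqref{h1} and \eqref{h4}, condition \eqref{adm} holds with $L=1/s$.

We evaluate the terms of \eqref{main}. Since $\|U\gamma-\varrho_t\|\le C\Theta$,
$$\int F|D\psi|^2\le\int m^2d\varrho=\frac1{n^2}\int P_t|D\varphi|^2d\varrho_t=I+o(1)\Theta.$$
Lemma \ref{l51}(i) then gives $\cN\le CI+o(1)\Theta$. In particular
\begin{equation}\label{last}
\Theta\le C(\Theta'+I).
\end{equation}
By \eqref{h4}, $\sup|\Delta P_t\varphi|=o(n^2)$. Hence, using Lemma \ref{l41},
\begin{align*}
\frac1n\int F\Delta\psi&=-\frac1{n^2}\int\Delta P_t\varphi\,d\varrho_t+o(1)\Theta\\
&=-\frac1{n^2}\int\Delta\varphi\,P_tU\,d\gamma+o(1)\Theta=I+o(1)\Theta.
\end{align*}
By Lemmas \ref{l52} and \ref{l53},
$$\frac1n\int F\log(fr^n)\le\frac{1-c_K}2\,I+\big(C\sqrt s+o(1)\big)\Theta.$$
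Substituting these three estimates in \eqref{main}, we obtain
$$\frac{kc_K}2\,I+c\,\Theta'\le C\sqrt s\,\Theta+o(1)(\Theta+I).$$
The constants here and in \eqref{last} do not depend on $s$. Fix $s$ small enough, depending only on $k$. Then $I=\Theta'=\Theta=0$ for all large $n$.

Since $f>0$ and $Q\ge1$, it follows that $\nu=z$ wherever $x\ne0$. So $r$ is constant and $M$ covers a round sphere. The sphere is simply connected, so $M$ is a round sphere, of radius $1$ by \eqref{hyp}.

Now suppose that for infinitely many $n$ there is a connected $k$-convex hypersurface, not a round sphere, for which \eqref{AF} fails or is an equality. After scaling, these hypersurfaces satisfy \eqref{hyp}, and we have a contradiction. This proves the theorem for connected $M$. If $M$ has several components, we add the inequalities for the components. As $a\mapsto a^{(n-k)/n}$ is strictly subadditive, \eqref{AF} then holds strictly. Round spheres give equality. \qed

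\section{Some Applications}

For star-shaped hypersurfaces, the following inequalities were obtained by Ding and Li \cite[Section 7]{DL}.

\begin{corollary}
Let $k\ge2$ and $n\ge n_0(k)$, and let $M$ be a smooth, closed, $k$-convex hypersurface immersed in $\mR^{n+1}$. Then
$$\int_Mp_k^\iota\,dA\ge\omega_n^{\frac{k\iota}n}A(M)^{\frac{n-k\iota}n}\qquad\text{for every }\iota\ge1,$$
with equality only for round spheres.
\end{corollary}

\begin{proof}
H\"older's inequality gives $\int_Mp_k^\iota\,dA\ge(\int_Mp_k\,dA)^\iota A(M)^{1-\iota}$. Now apply Theorem \ref{t1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
By the Gauss equation, $H^2-|h|^2=R=n(n-1)p_2>0$. So the mean curvature vector never vanishes, and we can choose $\nu$ with $H>0$. Then $M$ is $2$-convex, and Theorem \ref{t1} applies with $k=2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} Agostiniani V., Fogagnolo M., Mazzieri L., Minkowski inequalities via nonlinear potential theory. \emph{Arch. Ration. Mech. Anal.}, \textbf{244} (2022), 51--85.

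\bibitem{BGL} Bakry D., Gentil I., Ledoux M., \emph{Analysis and geometry of Markov diffusion operators}. Grundlehren Math. Wiss., Vol. 348. Springer, 2014.

\bibitem{B} Brendle S., The isoperimetric inequality for a minimal submanifold in Euclidean space. \emph{J. Amer. Math. Soc.}, \textbf{34} (2021), 595--603.

\bibitem{BE} Brendle S., Eichmair M., Proof of the Michael--Simon--Sobolev inequality using optimal transport. \emph{J. Reine Angew. Math.}, \textbf{804} (2023), 1--10.

\bibitem{C} Castillon P., Submanifolds, isoperimetric inequalities and optimal transportation. \emph{J. Funct. Anal.}, \textbf{259} (2010), 79--103.

\bibitem{CW1} Chang S.-Y. A., Wang Y., Inequalities for quermassintegrals on $k$-convex domains. \emph{Adv. Math.}, \textbf{248} (2013), 335--377.

\bibitem{CW2} Chang S.-Y. A., Wang Y., Some higher order isoperimetric inequalities via the method of optimal transport. \emph{Int. Math. Res. Not.} (2014), 6619--6644.

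\bibitem{DL} Ding S., Li G., A class of curvature flows expanded by support function and curvature function in the Euclidean space and hyperbolic space. \emph{J. Funct. Anal.}, \textbf{282} (2022), 109305.

\bibitem{FIL} Fathi M., Indrei E., Ledoux M., Quantitative logarithmic Sobolev inequalities and stability estimates. \emph{Discrete Contin. Dyn. Syst.}, \textbf{36} (2016), 6835--6853.

\bibitem{FM} Fogagnolo M., Mazzieri L., A sharp total mean curvature inequality in $\mR^3$. arXiv:2612.06586.

\bibitem{G} Gerhardt C., Flow of nonconvex hypersurfaces into spheres. \emph{J. Diff. Geom.}, \textbf{32} (1990), 299--314.

\bibitem{GL} Guan P., Li J., The quermassintegral inequalities for $k$-convex starshaped domains. \emph{Adv. Math.}, \textbf{221} (2009), 1725--1732.

\bibitem{HS} Huisken G., Sinestrari C., Convexity estimates for mean curvature flow and singularities of mean convex surfaces. \emph{Acta Math.}, \textbf{183} (1999), 45--70.

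\bibitem{L} Li J., The quermassintegral inequalities for $k$-convex spiral-star-shaped domains. arXiv:2610.35394.

\bibitem{LL1} Li J., Li X., Minkowski inequality for $(n-1)$-convex hypersurfaces. arXiv:2612.04335.

\bibitem{LL2} Li J., Li X., Minkowski inequality for surfaces. arXiv:2612.06212.

\bibitem{LT} Lin M., Trudinger N. S., On some inequalities for elementary symmetric functions. \emph{Bull. Austral. Math. Soc.}, \textbf{50} (1994), 317--326.

\bibitem{Q} Qiu G., A family of higher-order isoperimetric inequalities. \emph{Commun. Contemp. Math.}, \textbf{17} (2015), 1450015.

\bibitem{R} Rothaus O. S., Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators. \emph{J. Funct. Anal.}, \textbf{42} (1981), 110--120.

\bibitem{SW} Sheng W., Wang Y., Alexandrov--Fenchel inequalities for closed axisymmetric hypersurfaces. arXiv:2610.15311.

\bibitem{T} Trudinger N. S., Isoperimetric inequalities for quermassintegrals. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, \textbf{11} (1994), 411--425.

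\bibitem{U} Urbas J., On the expansion of starshaped hypersurfaces by symmetric functions of their principal curvatures. \emph{Math. Z.}, \textbf{205} (1990), 355--372.

\end{thebibliography}
\end{document}
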